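# The optimal character bound for finite linear and unitary groups, with applications to cutoff and Fuchsian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every noncentral element $g$ of $\mathrm{GL}_n(q)$ or $\mathrm{GU}_n(q)$, we show that the best exponent $\alpha$ in the bound $|\chi(g)|/\chi(1)\le\chi(1)^{-\alpha}$ is $(\operatorname{supp}(g)/n)(1+O(1/n))$, uniformly in $q$ and $g$. We deduce that products of conjugacy classes mix when their total support passes $n+O(1)$, and we compute the limit profile. We also prove the conjecture of Larsen, Taylor and Tiep on representations of Fuchsian groups.

## 1. Results

Let $q$ be a prime power, $\varepsilon=\pm1$ and $Q=\varepsilon q$. Let $G=G_n$ be $\mathrm{GL}_n(q)$ if $\varepsilon=1$ and $\mathrm{GU}_n(q)$ if $\varepsilon=-1$. The *support* of $g\in G$ is the codimension of its largest eigenspace over $\overline{\mathbb F}_q$. All constants, including those in $O(\cdot)$, are absolute unless indicated otherwise.

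**Theorem 1.** There is a constant $C$ such that the following hold for all $n\ge C$, all $q$, and every noncentral $g\in G$ of support $s$.

(a) Every irreducible character $\chi$ satisfies
$$|\chi(g)|/\chi(1)\le\chi(1)^{-\frac sn\left(1-\frac Cn\right)}.$$

(b) Some nonlinear irreducible character $\chi$ satisfies $|\chi(g)|/\chi(1)\ge\chi(1)^{-\frac sn(1+\frac Cn)}$.

Now take conjugacy classes $\mathcal C_1,\dots,\mathcal C_t$ of supports $s_i$, and put $m=\sum s_i$. Choose $x_i\in\mathcal C_i$ uniformly and independently. The product $x_1\cdots x_t$ lies in a fixed fibre $\Omega$ of the determinant. Let $F$ be its density with respect to the uniform probability measure on $\Omega$, and put $d_{TV}=\frac12\|F-1\|_1$.

**Theorem 2.** There is a constant $C$ such that the following hold for $n\ge C$.

(a) If $m\le n-r$ with $r\ge1$, then $d_{TV}\ge1-Cq^{1+r-r^2}$.

(b) If $m\ge n+C$, then $\|F-1\|_2\le q^{C-(m-n)/3}$.

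(c) If $m\ge2n+C$, then $\|F-1\|_\infty\le q^{C-(m-2n)/3}$. In particular, $\mathcal C_1\cdots\mathcal C_t=\Omega$ if $m>2n+3C$.

So the walk driven by any class of support $s\ge 1$ mixes at time $n/s+O(1)$, with a bounded window. The threshold in (c) is also optimal up to an additive constant: two regular classes have $m=2n-2$, and their product misses $1$ unless they are mutually inverse.

**Theorem 3.** Fix $q$, $\varepsilon$, an integer $c$ and $\eta>0$. Let $n\to\infty$, with $m=n+c$ and all $s_i\le(\frac12-\eta)n$. Then $d_{TV}\to\frac12\sum_{r\ge0}\pi(r)\,|\Psi_c(r)-1|$, where
$$\pi(r)=\frac1{|G_r|}\prod_{l>r}(1-\varepsilon Q^{-l}),\qquad \Psi_c(r)=\sum_{k=0}^r\varepsilon^kQ^{-ck}{r\brack k}_Q\prod_{l>c+k}(1-Q^{-l}).$$

**Theorem 4.** Let $\Gamma$ be a cocompact oriented Fuchsian group of genus $h$ with periods $a_1,\dots,a_r$. Put $v=2h-2+\sum(1-1/a_i)>0$ and $A=\operatorname{lcm}(a_i)$. For every prime power $q$ coprime to $A$,
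$$|\mathrm{Hom}(\Gamma,\mathrm{GL}_n(q))|\sim c_{q,n}\,q^{(1+v)n^2}\qquad(n\to\infty),$$
where $c_{q,n}=(q-1)q^ef\!\left(\frac{i\log q}{2\pi}\right)>0$. Here $e$ is rational, and $f$ is a meromorphic modular form of weight in $\frac12\mathbb Z$, holomorphic on the upper half plane, with integer Fourier coefficients. Both depend only on $\Gamma$, $q\bmod A$ and $n\bmod 2A$.

### Previous results

The best general bound was that of Larsen and Tiep [LT, Theorem 5.5]: $|\chi(g)|/\chi(1)\le\chi(1)^{-\sigma s/n}$ for a small absolute constant $\sigma>0$. It determines mixing times up to a constant factor. Theorem 1 replaces $\sigma$ by the optimal $1-O(1/n)$.

Sharp exponents were known in restricted ranges:

- Bezrukavnikov, Liebeck, Shalev and Tiep [BLST] treat elements whose centralizer lies in a split Levi subgroup. Their bound loses a factor superexponential in $n$.
- Guralnick, Larsen and Tiep [GLT] prove $|\chi(g)|<2.43\,\chi(1)^{\max(1-1/(2\ell),\,1-s/n)}$ for characters of level $\ell$ up to a constant times $\sqrt n$.
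- Larsen, Taylor and Tiep [LTT] treat semisimple elements, with an exponent that approaches the optimal one only as $q\to\infty$.

Theorem 4 is Conjecture 1 of [LTT]. It was proved there for sufficiently large $q$ and for $\Gamma$ outside a list of 32 groups.

Hildebrand [H] proved cutoff for transvections. The limit profile of that walk is listed as open in [F], and is a special case of Theorem 3. Rodgers and Saxl [RS] proved that any $3n+4$ generating classes cover $\mathrm{SL}_n$. Sharp bounds and cutoff were recently obtained for symmetric groups [OTT, T2] and for compact classical groups [AGKL].

If $s<n/2$, then $g$ has a Jordan block of size one with eigenvalue in $Z(G)$, so its centralizer contains elements of every determinant. Its class therefore does not split in $\mathrm{SL}_n(q)$ or $\mathrm{SU}_n(q)$. Theorem 1(a) (by Clifford theory) and Theorems 2 and 3 thus apply to such classes of these groups. Using [LT] when $s\ge n/2$, every noncentral class of these groups has mixing time $n/s+O(1)$ for $n\ge C$. We do not prove the sharp character bound for classes that split, or for symplectic and orthogonal groups.

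### Method

Lewis and Morales [LM] evaluate Frobenius' formula for factorizations of a regular elliptic element by passing to a basis of $q$-binomial coefficients, which count pointwise fixed subspaces. We make this change of basis for every character, allowing all invariant subspaces; see (7). The pointwise fixed subspaces give the main term, and the profile $\Psi_c$ is an expansion in $q$-binomial coefficients.

In [LM] most characters vanish at the target element. Here they must be estimated. The main new tool is Lemma 6, a bound for Kostka–Foulkes polynomials whose loss is only exponential in $n$.

## 2. Background

We use the notation of [M] for symmetric functions. For a vector $w$ put $\sigma(w)=\sum w_i^2$. For a partition $\mu$ put $\mathrm n(\mu)=(\sigma(\mu')-|\mu|)/2$ and $b_\mu(t)=\prod_i\prod_{l=1}^{m_i(\mu)}(1-t^l)$. We repeatedly use the estimate
$$\tfrac14\le\prod_{l\in I}(1-t^l)\le4\qquad(-\tfrac12\le t\le\tfrac12,\ \ I\subseteq\{1,2,\dots\}).\tag{1}$$

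### The characteristic map

Let $M_k=\{x\in\overline{\mathbb F}_q^\times:x^{Q^k}=x\}$. Let $\Phi$ be the set of orbits of the $Q$th power map on $\overline{\mathbb F}_q^\times$. Let $\Theta$ be the set of its orbits on the direct limit of the character groups of the $M_k$, taken along the norm maps. Write $d(f)$ for the size of an orbit $f$, and put $Q_f=Q^{d(f)}$.

A *label* is a partition-valued function $\mu$ on $\Phi$ or $\Theta$ of finite weight $\|\mu\|=\sum d(f)|\mu(f)|$. There are at most $(2q+2)^n$ labels of weight $n$. Indeed, the weights of the rows form a composition of $n$, and there are at most $|M_w|\le(q+1)^w$ possible rows of weight $w$.

The classes of $G_n$ correspond to labels $\mu$ on $\Phi$ of weight $n$, where $\mu(f)$ is the Jordan type of each eigenvalue in $f$. The centralizer order is
$$a_\mu=\prod_f|Q_f|^{\sigma(\mu(f)')}\,b_{\mu(f)}(Q_f^{-1}).$$
Let $B$ be the ring of complex symmetric functions in alphabets $X_f$, $f\in\Phi$. Identify the indicator function of the class $\mu$ with
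$$\tilde P_\mu=\prod_fQ_f^{-\mathrm n(\mu(f))}P_{\mu(f)}(X_f;Q_f^{-1})\in B,$$
where $P$ denotes a Hall–Littlewood function. We multiply class functions in $B$. For $\varepsilon=1$ this product is parabolic induction.

For $\varphi\in\Theta$ of size $d$, choose a character $\xi\in\varphi$ of $M_d$. Define a formal alphabet $Y_\varphi$ by
$$p_r[Y_\varphi]=\sum_{x\in M_{rd}}\xi\big(x\,x^{Q^d}\cdots x^{Q^{(r-1)d}}\big)\,p_{rd/d(f_x)}[X_{f_x}],\tag{2}$$
where $f_x$ is the orbit of $x$.

We use the following theorem, due to Green for $\varepsilon=1$ [M, Ch. IV] and to Ennola and Kawanaka for $\varepsilon=-1$ (see [TV]).

> The functions $S_\lambda=\prod_\varphi s_{\lambda(\varphi)}[Y_\varphi]$ with $\|\lambda\|=n$ are, up to sign, exactly the irreducible characters of $G_n$. Moreover
> $$S_\lambda(1)=\pm\prod_{i=1}^n(Q^i-1)\prod_\varphi\frac{Q_\varphi^{\mathrm n(\lambda(\varphi))}}{\prod_h(Q_\varphi^h-1)},\tag{3}$$
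> where $h$ runs over the hook lengths of $\lambda(\varphi)$.

These sources include a sign $(-1)^{rd-1}$ in (2). Omitting it only transposes the partitions and changes overall signs.

Write $\mathbf 1\in\Theta$ for the trivial character. Then $h_k[Y_{\mathbf 1}]$ is the constant function $1$ on $G_k$. Twisting a character by $\xi\circ\det$ translates its label by $\xi$.

### Degrees and levels

For a class $\mu$, let $\gamma(\mu)$ list the column lengths of all the $\mu(f)$, each repeated $d(f)$ times. Its entries sum to $n$. Its largest entry is $n-s$, where $s$ is the support.

For $\chi=\pm S_\lambda$, let $\Lambda=\Lambda(\lambda)$ be the partition of $n$ listing the row lengths of all the $\lambda(\varphi)$, each repeated $d(\varphi)$ times. Put
$$j=n-\Lambda_1,\qquad N=N(\lambda)=\tfrac12(n^2-\sigma(\Lambda))=\sum_{a<b}\Lambda_a\Lambda_b.$$
We call $j$ the *level*. For $j<n/2$ it agrees with the level of [GLT]. The characters of level $0$ are the $q-\varepsilon$ characters $\xi\circ\det$. We have
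$$nj/2\le N\le nj-j^2/2,\qquad\chi(1)=q^{N+O(j)}.\tag{4}$$
The inequalities follow from $\Lambda_1^2\le\sigma(\Lambda)\le n\Lambda_1$. For the degree, (3) gives
$$\chi(1)=q^N\prod_{i\le n}(1-Q^{-i})\Big/\prod_{\varphi,h}(1-Q_\varphi^{-h}).$$
Apply (1) to the numerator and to the hooks of a longest row. At most $j$ boxes remain.

If $j<n/2$, the longest row belongs to an orbit of size one. After twisting we may assume $\lambda(\mathbf 1)_1=n-j$. We then call $\lambda$ *normalized*, and write $\bar\lambda$ for the label of weight $j$ obtained by deleting this row. Every label of weight $j$ arises exactly once in this way. It follows that, for every $j\ge1$, there are at most $q^{O(j)}$ characters of level $j$.

### Expansion over invariant subspaces

For a class function $u$ on $G_k$ we have
$$(u\,h_{n-k}[Y_{\mathbf 1}])(\mu)=\sum_{\kappa\subseteq\mu,\ \|\kappa\|=k}A_{\mu\kappa}\,u(\kappa),\qquad A_{\mu\kappa}=\prod_{f,c}Q_f^{\kappa'_{c+1}(\mu'_c-\kappa'_c)}{\mu'_c-\kappa'_{c+1}\brack\kappa'_c-\kappa'_{c+1}}_{Q_f},\tag{5}$$
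where the argument $f$ of the partitions is suppressed. For $\varepsilon=1$ this is Birkhoff's formula for the number of invariant subspaces of type $\kappa$ [B]. It is an identity for Hall polynomials, so it also holds for $\varepsilon=-1$.

Index $\gamma=\gamma(\mu)$ and $\tilde\gamma=\gamma(\kappa)$ by pairs (eigenvalue, column). Then (1) gives
$$|A_{\mu\kappa}|\le q^{\langle\tilde\gamma,\gamma-\tilde\gamma\rangle+O(k)}.\tag{6}$$

Expanding the Jacobi–Trudi determinant along its first row gives $s_{(a,\rho)}=\sum_i(-1)^ih_{a+i}\,s_{\rho/(1^i)}$. Hence, for normalized $\lambda$,
$$S_\lambda=\sum_\alpha(-1)^{j-\|\alpha\|}S_\alpha\,h_{n-\|\alpha\|}[Y_{\mathbf 1}],\qquad S_\lambda(\mu)=\sum_{\alpha,\kappa}(-1)^{j-\|\alpha\|}A_{\mu\kappa}S_\alpha(\kappa).\tag{7}$$
Here $\alpha$ runs over the labels obtained from $\bar\lambda$ by removing a vertical strip from $\bar\lambda(\mathbf 1)$. The second sum has at most $q^{O(j)}$ terms. Sheinfeld [S] used this classical identity to bound characters at cyclic primary elements.

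## 3. Kostka–Foulkes polynomials

For nonnegative vectors $\gamma,w$ with equal sums, define
$$D(\gamma,w)=\min\sum_{c,i}a_{ci}^2,\qquad E(\gamma,w)=\tfrac12\big(\sigma(\gamma)-D(\gamma,w)\big).$$
The minimum is over nonnegative real matrices with row sums $\gamma$ and column sums $w$. A related integer optimization appears in [BLST].

The function $D$ is convex, and symmetric in the entries of $w$. This gives the first property below, where $\trianglelefteq$ is dominance. The second follows by stacking matrices.
$$w\trianglelefteq\tilde w\ \Rightarrow\ D(\gamma,w)\le D(\gamma,\tilde w),\qquad D(\gamma\cup\tilde\gamma,w+\tilde w)\le D(\gamma,w)+D(\tilde\gamma,\tilde w).\tag{8}$$

**Lemma 5.** If $\gamma$ has sum $n$ and largest entry $n-s$, then
$$E(\gamma,\Lambda)\le\Big(1-\frac sn\Big)N-\frac sn\Big(1-\frac{2s}n\Big)_+\frac{j^2}2.$$

*Proof.* Let $\gamma_1=\delta=n-s$ and $p=\Lambda/n$. Write the rows of an optimal matrix as $\gamma_cu_c$, with $u_c$ a probability vector. Since $\sum\gamma_cu_c=np$,
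$$2\Big(\frac\delta nN-E\Big)=\sum_c\gamma_c\big[(\delta-\gamma_c)(1-\sigma(u_c))+\delta\,\sigma(u_c-p)\big].$$
Every term is nonnegative. If $s\le n/2$ and $c\ne1$, then $\gamma_c\le s$, so the bracket is at least
$$(n-2s)\big(1-2\langle u_c,p\rangle+\sigma(p)\big)\ge(n-2s)(1-p_1)^2.$$
Finally, $1-p_1=j/n$ and $\sum_{c\ne1}\gamma_c=s$. ∎

The Kostka–Foulkes polynomials are defined by $s_\nu=\sum_\mu K_{\nu\mu}(t)P_\mu(X;t)$. They have nonnegative coefficients, and $K_{\nu\mu}(1)$ is the Kostka number [M, III.6]. We also use the Pieri rule [M, III (3.2)]:
$$e_dP_\kappa=\sum_{\rho/\kappa\text{ a vertical }d\text{-strip}}\ \prod_c{\rho'_c-\rho'_{c+1}\brack\rho'_c-\kappa'_c}_t\,P_\rho.\tag{9}$$

**Lemma 6.** For partitions $\nu,\mu$ of $m$ and $0<t\le\frac12$,
$$K_{\nu\mu}(t)\le t^{D(\mu',\nu)/2-O(m)}.$$

*Proof.* Write $u^*=u[X/(1-t)]$. In the Hall inner product,
$$\langle s_\nu,P_\mu^*\rangle=K_{\nu\mu}(t)/b_\mu(t)\ge0,\qquad 2^{-m}\le b_\mu(t)\le1.$$

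Let $d=(d_1,\dots,d_r)$ list the columns of $\mu$ longer than $\sqrt m$, so that $r\le\sqrt m$. Let $\rho$ be the partition formed by the other columns. In (9) all coefficients are nonnegative, and adding a new first column has coefficient $1$. With $e_d=e_{d_1}\cdots e_{d_r}$, it follows that
$$K_{\nu\mu}(t)\le\langle s_\nu,e_d^*P_\rho^*\rangle=\sum_{\alpha,\beta}c^\nu_{\alpha\beta}\,\langle s_\alpha,e_d^*\rangle\,\langle s_\beta,P_\rho^*\rangle.\tag{10}$$

There are at most $2^m$ pairs $(\alpha,\beta)$. Each $c=c^\nu_{\alpha\beta}$ is at most $2^m$, because the character degrees of symmetric groups satisfy $cf^\alpha f^\beta\le f^\nu$ and $cf^\nu\le2^mf^\alpha f^\beta$. If $c\neq0$, then $\nu\trianglelefteq\alpha+\beta$, so (8) gives
$$D(\mu',\nu)\le D(d,\alpha)+D(\rho',\beta).$$
It therefore suffices to prove
$$\langle s_\beta,P_\rho^*\rangle\le t^{D(\rho',\beta)/2-O(m)},\qquad\langle s_\alpha,e_d^*\rangle\le t^{D(d,\alpha)/2-O(m)}.\tag{11}$$

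*Short columns.* Apply the Pieri argument to all the columns of $\rho$. Since $e_{\rho'}^*$ is Schur positive,
$$K_{\beta\rho}(t)\le\langle s_\beta,e_{\rho'}^*\rangle\le\langle h_\beta,e_{\rho'}^*\rangle=\sum_a\prod_{c,i}\frac{t^{\binom{a_{ci}}2}}{(1-t)\cdots(1-t^{a_{ci}})}.$$
The sum is over nonnegative integer matrices with row sums $\rho'$ and column sums $\beta$. Letting $t\to0$ shows that every monomial of $K_{\beta\rho}$ has degree at least $(D(\rho',\beta)-m)/2$.

A semistandard tableau of content $\rho$ has at most $\sqrt m$ distinct entries and at most $\sqrt m$ rows. It is determined by the multiplicity of each entry in each row, that is, by at most $m$ nonnegative integers of sum at most $m$. Hence $K_{\beta\rho}(1)\le4^m$. This proves the first bound in (11).

*Long columns.* We may assume $r\ge1$. By the dual Cauchy identity, $\langle s_\alpha,e_d^*\rangle$ is the coefficient of $y^d$ in $s_{\alpha'}(Z)$, where
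$$Z=\{y_ct^k:1\le c\le r,\ k\ge0\}.$$
It is therefore at most $y^{-d}s_{\alpha'}(Z)$ for any positive numbers $y_c$.

The point $d$ lies in the relative interior of the simplex $\{w\in\mathbb R_{\ge0}^r:\sum w_c=|\alpha|\}$. By convexity there is $x^0\in\mathbb R^r$ such that, on this simplex,
$$\tfrac12D(w,\alpha)+\langle x^0,w-d\rangle\ge\tfrac12D(d,\alpha).$$
Choose $x_c\in[x_c^0,x_c^0+1)$ with $x_c\equiv c/r\pmod1$, and put $y_c=t^{x_c}$. The elements $z_1>z_2>\cdots$ of $Z$ are then distinct integer powers of $\tau=t^{1/r}$.

Every monomial of $s_{\alpha'}(Z)$ is $z^{\alpha'}$ times a product of ratios $z_{i+1}/z_i\le\tau$. Comparison with the principal specialization gives
$$s_{\alpha'}(Z)\le z^{\alpha'}\,\tau^{-\mathrm n(\alpha')}s_{\alpha'}(1,\tau,\tau^2,\dots)=z^{\alpha'}\prod_h(1-\tau^h)^{-1},$$
where $h$ runs over the hook lengths of $\alpha$.

Boxes with equal hook length form an antichain, and a diagram containing an antichain of $k$ boxes has at least $k(k+1)/2$ boxes. So each hook length occurs at most $\sqrt{2m}$ times. The logarithm of the last product is therefore at most
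$$\sqrt{2m}\sum_{k\ge1}\frac1{k(\tau^{-k}-1)}\le\frac{\pi^2\sqrt{2m}}{6\log(1/\tau)}=O(r\sqrt m)=O(m).$$

Finally, $z^{\alpha'}=\prod_i(z_1\cdots z_{\alpha_i})$. For each $c$, the set $\{z_1,\dots,z_{\alpha_i}\}$ contains an initial segment of the progression $y_c,y_ct,\dots$. Let $a_{ci}$ be its length, and put $w_c=\sum_ia_{ci}$. Then $y^{-d}z^{\alpha'}$ is $t$ raised to the power
$$\langle x,w-d\rangle+\sum_{c,i}\binom{a_{ci}}2\ \ge\ \langle x^0,w-d\rangle-m+\tfrac12\big(D(w,\alpha)-m\big)\ \ge\ \tfrac12D(d,\alpha)-\tfrac32m.$$
This proves the second bound in (11). ∎

## 4. The main character estimate

Expand $S_\lambda=\sum_\nu c_\nu\prod_fs_{\nu(f)}[X_f]$, where $\nu$ runs over labels on $\Phi$ of weight $n$.

**Lemma 7.** We have $\sum_\nu|c_\nu|^2\le(3q/2)^n$. If $c_\nu\ne0$, then the partition $M=\sum_fd(f)\nu(f)$ dominates $\Lambda$.

*Proof.* In the inner product of class functions, the $\tilde P_\mu$ are orthogonal with squared norms $1/a_\mu$. This inner product is therefore $q^{-n}$ times the tensor product of the Hall–Littlewood inner products with parameters $Q_f^{-1}$.

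In the latter, power sums are orthogonal, with $\|p_\rho\|^2=z_\rho\prod_i(1-Q_f^{-\rho_i})^{-1}\ge(2/3)^{|\rho|}z_\rho$ [M, III.4]. In the Hall inner product, $\|p_\rho\|^2=z_\rho$ and Schur functions are orthonormal. Since $S_\lambda$ has norm $1$ as a class function, the first claim follows.

For the second claim, choose alphabets $Z_f$ of $k_f$ complex numbers, almost all empty, and put $k=\sum d(f)k_f$. With $u$ an indeterminate, make the plethystic substitution
$$X_f\mapsto X_f-u^{d(f)}Z_f.$$
We claim that it sends $Y_\varphi$ to $Y_\varphi-u^{d}W_\varphi$, where $d=d(\varphi)$ and $W_\varphi$ consists of $k$ complex numbers.

To see this, split $f$ into orbits $o$ of $x\mapsto x^{Q^d}$. They have a common size $e$. By (2), a letter $z$ of $Z_f$ and an orbit $o$ contribute $e\,\theta^{r/e}$ to $p_r(W_\varphi)$ if $e\mid r$, and $0$ otherwise, where
$$\theta=\xi\Big(\prod_{x\in o}x\Big)z^{ed/d(f)}.$$
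This is the $r$th power sum of the $e$th roots of $\theta$. So each letter of $Z_f$ contributes $d(f)$ letters to $W_\varphi$, as claimed.

If $Z$ has $k$ letters, then $s_\rho[X-uZ]$ has degree at most $\sum_i\min(\rho_i,k)$ in $u$. The coefficient of that power is
$$\pm s_{(\rho'_1,\dots,\rho'_k)}(Z)\,s_{((\rho_i-k)_+)_i}[X].$$
As functions of $Z$ and $X$, these coefficients are linearly independent for distinct $\rho$. So for generic $Z_f$ there is no cancellation in the top degree of the expansion of $S_\lambda$. Comparing degrees, every $\nu$ with $c_\nu\ne0$ satisfies
$$\sum_fd(f)\sum_i\min(\nu(f)_i,k_f)\le\sum_i\min(\Lambda_i,k).$$
Given such a $\nu$ and $a\ge1$, take $k_f=\nu(f)_a$. The left side is $ak+\sum_{i>a}M_i$. The right side is at most $ak+\sum_{i>a}\Lambda_i$. Hence $M\trianglerighteq\Lambda$. ∎

**Theorem 8.** For every $n$, every character $\chi=\pm S_\lambda$ of level $j$, and every class $\mu$,
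$$|\chi(\mu)|\le q^{E(\gamma(\mu),\Lambda)+O(j)}.$$

*Proof.* Put $\gamma=\gamma(\mu)$. We first prove the bound with $O(n)$ in place of $O(j)$. By definition,
$$S_\lambda(\mu)=\sum_\nu c_\nu\prod_fQ_f^{\mathrm n(\mu(f))}K_{\nu(f)\mu(f)}(Q_f^{-1}).$$
Only labels with $|\nu(f)|=|\mu(f)|$ for all $f$ contribute, and there are at most $2^n$ of them. By Lemma 6 with $t=|Q_f|^{-1}$, and by (8), each product has absolute value at most
$$q^{\sum_fd(f)E(\mu(f)',\nu(f))+O(n)}\le q^{E(\gamma,M)+O(n)}.$$
By Lemma 7, $|c_\nu|\le q^{O(n)}$, and $E(\gamma,M)\le E(\gamma,\Lambda)$ whenever $c_\nu\ne0$. This gives the bound with $O(n)$, which settles the case $j\ge n/2$.

For $j<n/2$, normalize $\lambda$ and use (7). Apply (6), and apply the bound just proved to $S_\alpha(\kappa)$, whose weight is at most $j$. With $\tilde\gamma=\gamma(\kappa)$, each term has absolute value at most
$$q^{\langle\tilde\gamma,\gamma-\tilde\gamma\rangle+E(\tilde\gamma,\Lambda(\alpha))+O(j)}.$$
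Adjoin the column $\gamma-\tilde\gamma$ to an optimal matrix for $(\tilde\gamma,\Lambda(\alpha))$. This gives the first inequality in
$$\langle\tilde\gamma,\gamma-\tilde\gamma\rangle+E(\tilde\gamma,\Lambda(\alpha))\le E\big(\gamma,(n-\|\alpha\|,\Lambda(\alpha))\big)\le E(\gamma,\Lambda).$$
The second holds because $(n-\|\alpha\|,\Lambda(\alpha))$ dominates $\Lambda$. Summing the $q^{O(j)}$ terms finishes the proof. ∎

## 5. Small support and the proof of Theorem 1

When $s$ is small, the error $q^{O(j)}$ is too large. The next two lemmas handle low and high levels respectively. Put
$$\omega_j=\prod_{l=0}^{j-1}(Q^j-Q^l)=\varepsilon^j|G_j|.$$

**Lemma 9.** Let $\lambda$ be normalized of level $j\ge1$. Suppose that $\operatorname{rank}(g-1)=s\ge0$ and $s+j<n/2$. Then
$$S_\lambda(g)=S_{\bar\lambda}(1)\frac{Q^{j(n-s)}}{\omega_j}(1+\theta),\qquad|\theta|\le q^{-(n-2s)+O(j)}.$$

*Proof.* In (7), consider the term where $\alpha=\bar\lambda$ and $\kappa$ is the identity class of $G_j$. It equals
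$$S_{\bar\lambda}(1){n-s\brack j}_Q=S_{\bar\lambda}(1)\frac{Q^{j(n-s)}}{\omega_j}\prod_{l=0}^{j-1}(1-Q^{l-n+s}),$$
which has the required form.

In every other term, the first column of $\kappa$ at the eigenvalue $1$ has length $j-i$ for some $i\ge1$. The other entries of $\gamma(\kappa)$ sum to at most $i$, and the corresponding entries for $g$ are at most $s$. Up to $O(j)$, the exponent in (6) is therefore at most
$$(j-i)(n-s-j+i)+is\le j(n-s-j)-(n-2s-2j).$$
Also $N(\alpha)\le N(\bar\lambda)$, so (4) gives $|S_\alpha(\kappa)|\le|S_\alpha(1)|\le q^{O(j)}|S_{\bar\lambda}(1)|$. There are at most $q^{O(j)}$ terms, and $|\omega_j|\asymp q^{j^2}$. ∎

**Lemma 10.** There is a constant $C_1$ such that, if $\operatorname{rank}(g-1)=s\le n/2$ and $\chi$ has level $j$, then
$$|\chi(g)|/\chi(1)\le q^{-s(j-C_1(s+\log n))}.$$

*Proof.* The argument is a formal version of averaging over a unipotent radical, as in [BLST, S]. Let $R_r$ be the maximum of $|\chi(x)|/\chi(1)$ over $x$ with $\operatorname{rank}(x-1)=r$. Thus $R_0=1$.

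Take a class $\mu$ of such elements, with $1\le r\le s$. Delete its first column at the eigenvalue $1$, obtaining a label $\kappa$ of weight $r$. For any class $\rho$ put
$$\Pi_\rho=a_\rho\tilde P_\rho=\sum_\alpha\overline{S_\alpha(\rho)}\,S_\alpha.$$
Let $\mathrm{id}$ be the identity class of $G_{n-r}$, and write $\Pi_{\mathrm{id}}\Pi_\kappa=\sum_\rho w_\rho\Pi_\rho$. The $w_\rho$ are real. With $\chi=\pm S_\lambda$, comparing coefficients of $S_\lambda$ gives
$$\sum_\rho w_\rho S_\lambda(\rho)=\sum_{\|\alpha\|=r,\ \|\beta\|=n-r}c^\lambda_{\alpha\beta}\,S_\alpha(\kappa)S_\beta(1),\tag{12}$$
where $c^\lambda_{\alpha\beta}$ is a product of Littlewood–Richardson coefficients.

*The left side.* By (9), $\rho$ arises from $\kappa$ by adding a vertical $(n-r)$-strip at the eigenvalue $1$. The first column of $\rho(1)$ has length $n-r+i$ for some $i\ge0$. The remaining columns form $\kappa(1)$ with a vertical $i$-strip removed. So there are at most $2^r$ such $\rho$, and $i=0$ exactly when $\rho=\mu$.

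The partitions involved have at most $r+1$ columns, so (1) and (9) give
$$|w_\rho|=q^{\binom{n-r}2+\mathrm n(\kappa(1))-\mathrm n(\rho(1))+O(r)}.$$
Removing $i$ boxes from $\kappa(1)$ lowers $\mathrm n$ by at most $ir$. Hence $|w_\mu|\ge q^{-O(r)}$, and in general $|w_\rho|\le q^{-i(n-2r)+O(r)}$.

*The right side.* There are at most $q^{O(r)}$ labels $\alpha$ and at most $(n+1)^r$ labels $\beta\subseteq\lambda$. Moreover $c^\lambda_{\alpha\beta}\le r!$ and $|S_\alpha(\kappa)|\le|G_r|\le q^{O(r^2)}$. Next,
$$N(\lambda)-N(\beta)\ge nr-r^2/2-r\Lambda_1=rj-r^2/2.$$
Removing one box changes hook lengths in only one row and one column. By (1), it changes $\prod(1-Q_\varphi^{-h})$ by a bounded factor. So (3) gives $|S_\beta(1)|\le\chi(1)q^{-rj+O(r^2)}$.

Thus (12) yields a constant $C_0$ with
$$R_r\le q^{-rj+C_0r(r+\log n)}+q^{C_0r}\max_{1\le i\le r}q^{-i(n-2r)}R_{r-i}.$$
Put $L=(C_0+3)(s+\log n)$. We prove $R_r\le q^{-r(j-L)}$ for $r\le s$ by induction. Given this bound for smaller indices, and using $j\le n$, each of the two terms above is at most $\frac12q^{-r(j-L)}$. ∎

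**Proposition 11.** There is a constant $C$ such that, for $n\ge C$, every $g$ of support $s$ and every irreducible $\chi$ satisfy
$$\log_q\frac{|\chi(g)|}{\chi(1)}\le-\frac sn\Big(N+\Big(1-\frac{2s}n\Big)_+\frac{j^2}4-Cj\Big).$$

*Proof.* We may assume $s,j\ge1$. Choose $0<\eta_1<1/4$ so that Lemma 9 gives $|\theta|\le q^{-n/2}$ whenever $s,j\le\eta_1n$. Then choose $0<\eta_0\le\eta_1$ so that $C_1(\eta_0n+\log n)\le\eta_1^2n/4$ for large $n$.

If $s>\eta_0n$, combine Theorem 8, Lemma 5 and (4). The error $O(j)$ is then $O(sj/n)$.

Suppose $s\le\eta_0n$. Multiplying $g$ by a central element, we may assume $\operatorname{rank}(g-1)=s$.

If $j\le\eta_1n$, normalize $\lambda$ and apply Lemma 9 at $g$ and at $1$. For large $n$, the ratio is at most $q^{-js}(1+O(q^{-n/2}))\le q^{-js+1/n}$. By (4), $js-1/n\ge\frac sn(N+j^2/2-j)$.

If $j>\eta_1n$, Lemma 10 bounds the ratio by $q^{-s(j-j^2/(4n))}$. By (4), $j-j^2/(4n)\ge(N+j^2/4)/n$. ∎

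*Proof of Theorem 1.* By (4), $j\le2N/n$ and $\log_q\chi(1)=N(1+O(1/n))$. So Proposition 11 gives (a). These estimates also show that $\chi(1)\ge q^{nj/3}$ for large $n$. In particular, the linear characters are exactly those of level $0$.

For (b) with $s\le n/4$, take a character of level $1$. It has degree $q^{n+O(1)}$, and Lemma 9 shows that its ratio has absolute value at least $q^{-s-1/n}$.

For $s>n/4$, put $\delta=n-s$. It suffices to find a nonlinear $\chi$ with $|\chi(g)|\ge\chi(1)^{(\delta-O(1))/n}$.

Let $f$ be the orbit of an eigenvalue whose eigenspace has dimension $\delta$, and put $d=d(f)$. Let $\kappa$ be the label consisting of a single box at $f$. By (5), the function $\tilde P_\kappa h_{n-d}[Y_{\mathbf 1}]$ takes the value $(Q_f^\delta-1)/(Q_f-1)$ at $g$.

The coefficients of $\tilde P_\kappa$ in the basis $S_\alpha$ have absolute value at most $1$. By Pieri's rule, our function is therefore a combination of characters of level at most $d$, with coefficients of total absolute value at most $q^{O(d)}$. One of these characters satisfies
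$$|\chi(g)|\ge q^{d(\delta-O(1))},\qquad\chi(1)\le q^{d(n+O(1))}.$$
If $\delta$ exceeds a suitable constant, this $\chi$ is nonlinear and has the required property.

For bounded $\delta$, use
$$\sum_{\chi(1)>1}|\chi(g)|^2=|C_G(g)|-(q-\varepsilon)\ge1.$$
There are at most $q^{O(j)}$ characters of level $j$. So some nonlinear $\chi$ has $|\chi(g)|\ge q^{-O(j)}\ge\chi(1)^{-O(1/n)}$. ∎

## 6. Products of conjugacy classes

Choose $g_i\in\mathcal C_i$ and put $\hat F(\chi)=\chi(1)\prod_i\big(\chi(g_i)/\chi(1)\big)$. Frobenius' formula gives
$$F(x)=\frac1{q-\varepsilon}\sum_\chi\hat F(\chi)\overline{\chi(x)}\qquad(x\in\Omega).\tag{13}$$
The linear characters contribute $1$. By orthogonality, any partial sum of (13) has squared $L^2(\Omega)$ norm at most the corresponding sum of $|\hat F(\chi)|^2$.

*Proof of Theorem 2.* For large $n$ we have $N-Cj\ge nj/3$. So Proposition 11 and (4) give
$$|\hat F(\chi)|\le q^{O(j)-(m-n)j/3}\quad(m\ge n),\qquad\chi(1)|\hat F(\chi)|\le q^{O(j)-(m-2n)j/3}\quad(m\ge2n).$$
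Summing over the at most $q^{O(j)}$ characters of each level $j\ge1$ proves (b) and (c).

For (a), let $a_i$ be an eigenvalue of $g_i$ with largest eigenspace, and put $a=\prod a_i$. Intersecting eigenspaces shows that $\dim\ker(x_1\cdots x_t-a)\ge n-m\geq r$.

On the other hand, consider a uniform element of $G$. Since $a_\mu$ is a product over eigenvalue orbits, the probability of Jordan type $\rho$ at $a$ is at most
$$|Q_{f_a}|^{-\sigma(\rho')}/b_\rho(Q_{f_a}^{-1})\le2^{\rho'_1}q^{-\sigma(\rho')}.$$
Sum over $\rho'_1\ge r$, using $\prod_{k\ge1}(1-q^{-k^2})^{-1}\le4$, and multiply by $|G|/|\Omega|\le q+1$. This gives
$$\Pr_{x\in\Omega}\big(\dim\ker(x-a)\ge r\big)=O(q^{1+r-r^2}),\tag{14}$$
which proves (a). ∎

*Proof of Theorem 3.* Constants here may depend on $q$, $c$ and $\eta$. Multiply the classes by scalars so that $\operatorname{rank}(g_i-1)=s_i$, and discard identity factors. Then $t\le n+c$. Write $r(x)=\dim\ker(x-1)$.

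As in Teyssier [T1], we truncate (13). Proposition 11 gives $|\hat F(\chi)|\le q^{-\eta j^2/4+O(j)}$ for large $n$. So the sum of the terms of level greater than $J$ tends to $0$ in $L^2(\Omega)$ as $J\to\infty$, uniformly in $n$.

Now fix $j$. On $\Omega$, the $q-\varepsilon$ twists of a character contribute equal terms to (13), and exactly one of them is normalized. By Lemma 9, for normalized $\lambda$,
$$S_\lambda(1)\prod_i\frac{S_\lambda(g_i)}{S_\lambda(1)}\longrightarrow S_{\bar\lambda}(1)\frac{Q^{-cj}}{\omega_j}.$$
Up to $o(1)$ in $L^2(\Omega)$, level $j$ therefore contributes $Q^{-cj}\overline{U_j}/\omega_j$, where $U_j=\sum_\lambda S_{\bar\lambda}(1)S_\lambda$, summed over normalized labels of level $j$.

We compute $U_j$ in the $q$-binomial basis. By (7) and Pieri's rule,
$$U_j=\sum_{i+k=j}(-1)^i\sum_{\|\alpha\|=k}(e_i[Y_{\mathbf 1}]S_\alpha)(1)\cdot S_\alpha h_{n-k}[Y_{\mathbf 1}].$$
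Class functions $u$ on $G_i$ and $u'$ on $G_k$ satisfy $(uu')(1)={i+k\brack i}_Qu(1)u'(1)$. Together with $\sum_i(-1)^ie_ih_{k-i}=0$ for $k\ge1$ and the $q$-binomial theorem, this gives $e_i[Y_{\mathbf 1}](1)=Q^{\binom i2}$. Also, $\sum_\alpha S_\alpha(1)S_\alpha$ is the regular character of $G_k$. So (5) gives
$$U_j(x)=\sum_{i+k=j}(-1)^iQ^{\binom i2}{j\brack i}_Q\,|G_k|\,{r(x)\brack k}_Q.$$

We now use the identity $\omega_{i+k}=\omega_i\omega_kQ^{ik}{i+k\brack i}_Q$ and Euler's identity
$$\sum_{i\ge0}\frac{Q^{\binom i2}z^i}{\omega_i}=\prod_{l\ge1}(1+zQ^{-l}).$$
They yield $\sum_{j\geq0}Q^{-cj}U_j/\omega_j=\Psi_c(r)$, as functions of $r=r(x)$. The partial sums are bounded by $q^{r^2/4+O(r+1)}$.

It remains to find the law of $r(x)$ on $\Omega$. By (5), the function ${r(x)\brack k}_Q$ equals $|G_k|^{-1}\sum_\alpha S_\alpha(1)S_\alpha h_{n-k}[Y_{\mathbf 1}]$. For $k<n$, its only linear constituent is the trivial character, with coefficient $1/|G_k|$. So its mean on $\Omega$ is $1/|G_k|$. For $k=n$, the mean is at most $(q+1)/|G_n|$. By $q$-binomial inversion and Euler's identity,
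$$\Pr_\Omega(r(x)=r)\longrightarrow\sum_{i\ge0}\frac{(-1)^iQ^{\binom i2}}{|G_{r+i}|}{r+i\brack i}_Q=\pi(r).$$
This is the Rudvalis–Shinoda distribution. Let $n\to\infty$ and then $J\to\infty$. The bound (14) justifies dominated convergence, and the theorem follows. ∎

## 7. Proof of Theorem 4

Here $\varepsilon=1$, and constants may depend on $\Gamma$. The Frobenius–Hurwitz formula (see [LTT, §1]) states that
$$|\mathrm{Hom}(\Gamma,G)|=|G|^{2h-1}\sum_\chi\chi(1)^{2-2h-r}\prod_{i=1}^r\ \sum_{x^{a_i}=1}\chi(x).\tag{15}$$

Let $a$ be one of the $a_i$. Classes of elements with $x^a=1$ correspond to vectors $(m_\zeta)_{\zeta^a=1}$ of nonnegative integers with sum $n$ and $m_{\zeta^q}=m_\zeta$. For such a class, $\gamma=(m_\zeta)$. Put
$$\Delta=\sum_\zeta(m_\zeta-n/a)^2=\sigma(\gamma)-n^2/a.$$
The class has size
$$|G|\Big/\prod_o|\mathrm{GL}_{m_o}(q^{|o|})|=O\big(q^{(1-1/a)n^2-\Delta}\big),\tag{16}$$
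where $o$ runs over the Frobenius orbits of $a$th roots of unity.

Since $\gamma$ has $a$ entries, Cauchy–Schwarz gives $D(\gamma,\Lambda)\ge\sigma(\Lambda)/a$. Hence $E(\gamma,\Lambda)\le N/a+\Delta/2$. The sum of $q^{-\Delta/2}$ over all integer vectors is bounded. So Theorem 8 and (16) give
$$\sum_{x^a=1}|\chi(x)|=O\big(q^{(1-1/a)n^2+N/a+O(j)}\big).$$
By (4), a character of level $j\ge1$ therefore contributes at most $q^{(1+v)n^2-vN+O(j)}$ in absolute value to (15). Since $N\ge nj/2$, these characters together contribute $O(q^{(1+v)n^2-vn/3})$ for large $n$.

The linear characters contribute $(q-1)|G|^{2h-1}$ times the number of tuples $(x_i)$ with $x_i^{a_i}=1$ and $\prod\det x_i=1$. To count these tuples, put $\phi(y)=\prod_{l\ge1}(1-y^l)$ and
$$\vartheta_n(y)=\sum_{(m_{i,\zeta})}y^{\sum_i\sum_{\zeta^{a_i}=1}(m_{i,\zeta}-n/a_i)^2}.$$
The sum is over all integer arrays satisfying
$$\sum_\zeta m_{i,\zeta}=n,\qquad m_{i,\zeta^q}=m_{i,\zeta},\qquad\prod_{i,\zeta}\zeta^{m_{i,\zeta}}=1.$$
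This set is nonempty, since we may take $m_{i,1}=n$ for all $i$. The product of all $a_i$th roots of unity is $\pm1$. So adding $2A/a_i$ to every $m_{i,\zeta}$ shows that $\vartheta_{n+2A}=\vartheta_n$.

Apply dominated convergence to (16) along each residue class of $n$ modulo $2A$. This gives the stated asymptotic formula, with
$$c_{q,n}=(q-1)\,\frac{\phi(q^{-1})^{2h-1+r}}{\prod_i\prod_o\phi(q^{-|o|})}\;\vartheta_n(q^{-1})>0.$$
In the inner product over $o$, the orbits are those of the $a_i$th roots of unity.

The centred arrays $(m_{i,\zeta}-n/a_i)$ form a rational translate of a full lattice in the space of Frobenius-invariant arrays with zero sum for each $i$. So $\vartheta_n(e^{2\pi iz})$ is a classical theta series, and is a modular form of weight in $\frac12\mathbb Z$. Up to a rational power of $e^{2\pi iz}$, the quotient of $\phi$'s is an eta quotient, with no zeros or poles on the upper half plane. Both have integer Fourier coefficients and depend only on $\Gamma$, $q\bmod A$ and $n\bmod2A$. Their product is the required form $f$. ∎
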